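# $G_{\mathbb C}$ connections with $L^p$ bounds on curvature in any dimension

Claude

*Autonomous unpublished manuscript*

> Taubes extended Uhlenbeck's compactness theorem to $PSL(2;\mathbb C)$ connections on 3-manifolds with $L^2$ bounds on curvature. This article treats every connected complex reductive group, every dimension $m\ge 3$, and every exponent $p\ge2$ greater than $m/2$. A divergent sequence has a renormalized limit, which is a harmonic 1-form with values in a Cartan subalgebra modulo the Weyl group. If this limit is regular, as it always is for $PSL(2;\mathbb C)$, then the connections converge off a closed set of codimension two. In general they reduce, up to a bounded error, to the centralizer of the limit.

Uhlenbeck [U] proved that connections with compact structure group and an $L^p$ bound on curvature form a weakly compact set modulo gauge when $p$ exceeds half the dimension. Taubes [T1] found what replaces this statement for the group $PSL(2;\mathbb C)$ in dimension 3 with $p=2$. In Section 1g of [T1] he proposed two extensions, one to groups of higher rank and one to higher dimensions with $p$ greater than half the dimension.

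Theorem 1.1 below gives the second extension for $PSL(2;\mathbb C)$. Theorems 1.1–1.3 together address the first, in all dimensions at once. They also apply to the Kapustin–Witten equations with any compact connected structure group. Section 1e says what is left open.

## 1. The $G_{\mathbb C}$ extension of Uhlenbeck's theorem

### a) Theorems 1.1, 1.2 and 1.3

The notation is set up in three parts.

*Part 1*: Let $M$ be a closed, connected Riemannian manifold of dimension $m\ge3$. Let $G$ be a compact, connected Lie group with an invariant inner product on its Lie algebra $\mathfrak g$. Fix a maximal torus $T$, with Lie algebra $\mathfrak t$ and Weyl group $W$. Let $P\to M$ be a principal $G$ bundle with adjoint bundle $\mathfrak g_P$.

A connection on $P\times_GG_{\mathbb C}$ has the form $\mathbb A=A+i\mathfrak a$, where $A$ is a connection on $P$ and $\mathfrak a$ is a $\mathfrak g_P$ valued 1-form. Its curvature is $F_A-\mathfrak a\wedge\mathfrak a+i\,d_A\mathfrak a$. Set

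$$\mathfrak f=(F_A-\mathfrak a\wedge\mathfrak a,\ d_A\mathfrak a,\ d_A^*\mathfrak a),\qquad \mathfrak F_p(\mathbb A)=\int_M|\mathfrak f|^p .$$

The functional of [T1] is $\mathfrak F_2$. Given a sequence $\mathbb A_n=A_n+i\mathfrak a_n$ of smooth connections, write $r_n=\|\mathfrak a_n\|_2$ and $\hat a_n=\mathfrak a_n/r_n$.

*Part 2*: The value of $\hat a_n$ at $x$ determines a $G$ orbit in $T^*_xM\otimes\mathfrak g$, denoted by $[\hat a_n](x)$. The space of orbits is metrized by the distance between orbits. An element whose components commute is conjugate to some $\xi\in T_x^*M\otimes\mathfrak t$, and $\xi$ is unique up to $W$.

The stabilizer of $\xi$ in $G$ is the centralizer of a torus, so it is connected. It equals $T$ exactly when the stabilizer of $\xi$ in $W$ is trivial.

*Part 3*: Let $\nu$ be a Hölder continuous section of $(T^*M\otimes\mathfrak t)/W$. Let $Z$ be the closed set where the order of the stabilizer of $\nu$ in $W$ exceeds its minimum over $M$. Call $\nu$ a *$W$-harmonic 1-form* if the following hold:

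- $Z$ has Hausdorff dimension at most $m-2$.
- Near each point of $M-Z$, the section $\nu$ lifts to a smooth, closed and coclosed $\mathfrak t$ valued 1-form.
- $|\nabla\nu|$ is square integrable on $M-Z$.

Call $\nu$ *regular* if its stabilizer in $W$ is trivial on $M-Z$. In this case the local lifts define a flat bundle $\mathcal T\to M-Z$ with fiber $\mathfrak t$ and holonomy in $W$, and $\nu$ is a harmonic $\mathcal T$ valued 1-form.

**Theorem 1.1**: *Suppose that $p\ge2$ and $p>m/2$, and that $\{\mathfrak F_p(\mathbb A_n)\}$ is bounded.*

- *If $\{r_n\}$ is bounded, then a subsequence of $\{\mathbb A_n\}$ converges weakly in $L^p_1$ after applying automorphisms of $P$.*
- *If $r_n\to\infty$, then there are a subsequence and a $W$-harmonic 1-form $\nu$ with $\|\nu\|_2=1$ for which the following hold.*
  1) *$[\hat a_n]$ converges to $\nu$ in $L^{2p}$. The convergence is uniform if $p>m$.*
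  2) *Suppose that $\nu$ is regular, and let $U$ be an open set with compact closure in $M-Z$. There are automorphisms $g_n$ of $P|_U$ such that $g_n^*A_n$ converges weakly in $L^p_1(U)$ to a connection $A$, and $g_n^*\hat a_n$ converges strongly in $L^p_1(U)$ to $\sigma\nu$. Here $\sigma:\mathcal T\to\mathfrak g_P$ is an $A$-covariantly constant isometry onto a bundle of Cartan subalgebras.*

The existence of $\nu$ requires much less than this.

**Theorem 1.2**: *Suppose that $r_n\to\infty$ and $r_n^{-2}\mathfrak F_2(\mathbb A_n)\to0$. Then a subsequence of $\{[\hat a_n]\}$ converges in $L^2$ and almost everywhere to a $W$-harmonic 1-form $\nu$ with $\|\nu\|_2=1$. Along this subsequence, $\|\nabla_{A_n}\hat a_n\|_2\to\|\nabla\nu\|_2$ and $r_n^{-1}\|F_{A_n}\|_2\to0$.*

The third theorem describes the connections whether or not $\nu$ is regular. Call $p$ *admissible* if $p=2$ or $p>\max(2,m/2)$. In particular, $p=2$ is admissible in every dimension. Set $q=2p$ if $p>m/2$, and set $q=2$ otherwise.

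**Theorem 1.3**: *Suppose that $p$ is admissible, that $\{\mathfrak F_p(\mathbb A_n)\}$ is bounded, and that $r_n\to\infty$. Pass to a subsequence given by Theorem 1.2. Fix $x\in M$, and let $L\subset G$ be the stabilizer of a representative of $\nu(x)$, with Lie algebra $\mathfrak l$. There exist $\kappa>1$, a ball $U$ centered at $x$ and, for all large $n$, relatively closed sets $H_n\subset U$ with the following properties.*

- *$\operatorname{vol}(H_n)\le\kappa r_n^{-q}$ and $\|F_{A_n}\|_{L^p(H_n)}\le\kappa$.*
- *$P$ has a reduction to $L$ over $U-H_n$. Use it to write $A_n=A^L_n+\alpha_n$ and $\mathfrak a_n=\mathfrak a_n^{\mathfrak l}+\mathfrak a_n^\perp$, with $\alpha_n$ and $\mathfrak a_n^\perp$ orthogonal to $\mathfrak l$. With norms taken over $U-H_n$,*
$$\|\alpha_n\|_2+\|\mathfrak a_n^\perp\|_p\le\kappa r_n^{-1}\qquad\text{and}\qquad\|F_{A_n}-\mathfrak a_n^{\mathfrak l}\wedge\mathfrak a_n^{\mathfrak l}\|_p\le\kappa .$$

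*In particular, if $\nu$ is regular, then $\{F_{A_n}\}$ is bounded in $L^p$ on each compact subset of $M-Z$.*

### b) Special cases

RANK ONE: If $G=SO(3)$ or $SU(2)$, then every nonzero $\nu$ is regular. The set $Z$ is its zero locus and $\mathcal T$ is a real line bundle. The case $m=3$, $p=2$ of Theorem 1.1 then gives the convergence of connections in Theorem 1.1a of [T1], on compact subsets of $M-Z$. It also gives the dimension bound in Theorem 1.1b there.

One clause of Theorem 1.1a is not reproduced, namely the $C^0$ convergence of $|\hat a_n|$. That clause cannot hold for every sequence when $p\le m$, because one can add to $\mathfrak a_n$ a tall spike with tiny $L^p_1$ norm. The pointwise arguments in [T1] concern a smoothed sequence.

THE GROUP $SL(3;\mathbb C)$: If $\nu$ is not regular, then its eigenvalues are $i\omega,i\omega,-2i\omega$ for a single valued, continuous 1-form $\omega$. Since $Z$ has zero $(m-1)$-dimensional measure, $\omega$ is in $L^2_1(M)$ and is harmonic on $M$. So $\nu$ is always regular when $b_1(M)=0$.

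THE KAPUSTIN–WITTEN EQUATIONS: Let $M$ be an oriented 4-manifold. These equations require that $d_A^*\mathfrak a=0$, and that the real and imaginary parts of $e^{i\theta}F_{\mathbb A}$ be respectively anti-self dual and self dual. Chern–Weil theory then gives
$$\mathfrak F_2(\mathbb A)=-\cos2\theta\int_M\langle F_A\wedge F_A\rangle,$$
and the integral depends only on $P$. Thus Theorems 1.2 and 1.3, with $p=2$, apply to every sequence of solutions with $r_n\to\infty$. The group $G$ is arbitrary, and $\theta$ may depend on $n$.

### c) Earlier work

Taubes treated the rank one Kapustin–Witten equations in [T3]. Haydys and Walpuski [HW] and Walpuski and Zhang [WZ] adapted his method to generalized Seiberg–Witten equations in dimension 3, and [WZ] reproves the theorem for flat $PSL(2;\mathbb C)$ connections. Parker [Pa] obtained smooth convergence off $Z$ for solutions of such equations. Finer results on $Z$ in rank one are in [T2], [Z] and [LPZ].

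In higher rank, Mochizuki [Mo] studied harmonic bundles on Riemann surfaces, and He [He] studied the Hitchin–Simpson equations on Kähler manifolds. Both use holomorphic spectral data. For flat connections, multivalued harmonic forms also arise from harmonic maps to buildings; see [KNPS] and [BDM]. I know of no earlier curvature bound like that in Theorem 1.3 for higher rank groups on general Riemannian manifolds.

The proof of Theorem 1.2 rests on ideas that are not mine. Li, Parise and Zhang [LPZ] proved a Weitzenböck formula for multivalued sections. They deduced that $\mathbb Z/2$ harmonic spinors minimize an energy, so that the theory of Almgren, De Lellis–Spadaro [DS1] and Stuvard [St] applies. Lemma 2.2 below is their formula for $d+d^*$, with their proof. The paper [LM] uses such a formula, together with an energy inequality, to show that a multivalued limit of monopoles is harmonic. Section 2c argues in the same way.

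### d) An overview of the proof

Section 2 identifies $\nu$ as a minimizer of a nonnegative functional on multivalued sections. This gives its continuity and the bound on $Z$.

The main new step is in Section 4. Convergence in $L^2$ allows small sets on which $\hat a_n$ is far from the orbit of $\nu(x)$, and curvature might concentrate there. Taubes excludes this with a frequency function. Here the distance from $\hat a_n$ to the orbit is shown to obey De Giorgi's level set inequality [DG]. This distance is a subsolution only near the orbit. A divergence identity (Lemma 4.2) controls what happens farther away, and a logarithmic cutoff joins the two regions. As a result, the exceptional sets have polynomially small volume and energy.

Off these sets, the part of $\hat a_n$ orthogonal to $\mathfrak l$ obeys an equation with a mass of order $r_n$, as in Section 3e of [T1] and in [Pa]. Section 5 turns this into an $L^p$ bound.

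### e) What is not proved

The regularity assumption in Item 2) of Theorem 1.1 cannot simply be dropped. Let $G=U(1)\times SU(2)$ and $M=\Sigma\times S^1$, with $\Sigma$ a surface of genus at least 2. Take the solutions of Hitchin's equations along a ray of Higgs fields whose determinant has simple zeros. Their curvatures are unbounded in $L^2$. Otherwise a renormalized limit would be a nonzero, normal, trace free holomorphic Higgs field, and the determinant of such a field is nonzero and has no simple zeros. Now add to $\mathfrak a_n$ a much larger central multiple of $dt$, where $t$ is the coordinate on $S^1$. Then $\nu$ is a multiple of $dt$ and $Z$ is empty.

I do not know whether, for non-regular $\nu$, the connections always converge off some larger set of codimension two. The case $m=3$, $p<2$ and the rectifiability of $Z$ are also not treated.

### f) Contents and conventions

Section 2 proves Theorem 1.2. Section 3 bounds $|\hat a_n|$ from above. Section 4 estimates the exceptional sets, and Section 5 proves Theorems 1.3 and 1.1.

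The symbol $c_0$ denotes a constant greater than 1 that is independent of $n$ and may increase from line to line. The notation $O(X)$ means a term with norm at most $c_0X$. Subscripts $i,j$ refer to an orthonormal frame, so $(\mathfrak a\wedge\mathfrak a)_{ij}=[\mathfrak a_i,\mathfrak a_j]$. The symbol $\nabla$ is the covariant derivative defined by $A$ and the Levi-Civita connection. The volume of a set $X$ is written $|X|$. The index $n$ is often omitted.

## 2. The renormalized limit

### a) A divergence identity

For $\mathfrak g_P$ valued 1-forms $y$ and $u$, define a vector field by
$$J(y,u)_i=\sum_j\big(\langle y_j,\nabla_ju_i\rangle-\langle y_i,\nabla_ju_j\rangle\big).$$
The second derivatives in its divergence form a commutator, so
$$\operatorname{div}J(y,u)=\langle\nabla y,\nabla u\rangle-\langle d_Ay,d_Au\rangle-\langle d_A^*y,d_A^*u\rangle+\operatorname{Ric}(y,u)+\sum_{i,j}\langle (F_A)_{ij},[u_i,y_j]\rangle. \tag{2.1}$$

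Fix $r\ge1$ and write $\hat a=\mathfrak a/r$, $\hat f=\mathfrak f/r$ and $\varepsilon=1/r$. Integrating (2.1) with $y=u=\hat a$ gives the Weitzenböck formula
$$\int_M\big(|\nabla\hat a|^2+r^2|\hat a\wedge\hat a|^2+r^{-2}|F_A|^2+\operatorname{Ric}(\hat a,\hat a)\big)=r^{-2}\mathfrak F_2(\mathbb A). \tag{2.2}$$

Let $Dy$ denote the collection of all $\nabla_iy_j$ and all $r[\hat a_i,y_j]$. Then $|D\hat a|^2=|\nabla\hat a|^2+2r^2|\hat a\wedge\hat a|^2$. Substitute $F_A=r^2\hat a\wedge\hat a+O(r|\hat f|)$ in (2.1) to get the first of the following identities. The second holds because $\nabla\hat a$ is symmetric and trace free up to $O(|\hat f|)$.
$$\begin{aligned}\operatorname{div}J(y,\hat a)&=\langle Dy,D\hat a\rangle+\operatorname{Ric}(y,\hat a)+O(|Dy||\hat f|),\\ J(y,\hat a)_i&=\langle y,\nabla_i\hat a\rangle+O(|y||\hat f|).\end{aligned} \tag{2.3}$$

### b) Multivalued sections

Let $\varsigma:\mathfrak g\to\mathfrak t$ send an element to its conjugate in a fixed closed Weyl chamber. It is a standard fact that $\varsigma$ is 1-Lipschitz.

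**Lemma 2.1**: *If $\xi,\xi'\in\mathbb R^m\otimes\mathfrak t$, then $\min_{w\in W}|\xi-w\xi'|\le c_0\min_{g\in G}|\xi-g\xi'|$.*

***Proof of Lemma 2.1***: Let $d$ be the minimum on the right. Fix $m|W|$ unit vectors in $\mathbb R^m$, any $m$ of which form a basis. For each such vector $v$, one has $|\varsigma(\xi(v))-\varsigma(\xi'(v))|\le d$. So some $w\in W$ obeys $|\xi(v)-w\xi'(v)|\le d$. A single $w$ serves for at least $m$ of the vectors, and this $w$ obeys $|\xi-w\xi'|\le c_0d$. ∎

Let $\mathbb E=T^*M\otimes\mathfrak t$. A *$Q$-valued section* $N$ of $\mathbb E$ assigns to each point an unordered $Q$-tuple $\{N_1,\dots,N_Q\}$ in the fiber. Let $\mathcal G$ be the usual metric on such tuples. The section is of class $L^2_1$ if, in each local trivialization, there is $\varphi\in L^2$ such that $\mathcal G(N,S)\in L^2_1$ and $|d\,\mathcal G(N,S)|\le\varphi$ for every constant tuple $S$. Three published results are needed.

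- **Approximation** [DS1, Proposition 4.4]. On a ball, an $L^2_1$ section $N$ is the $L^2$ limit as $\lambda\to\infty$ of sections with Lipschitz constant $O(\lambda)$ that equal $N$ off sets of volume $o(\lambda^{-2})$.
- **Lipschitz sections** [DS2, Lemma 1.1 and Theorem 2.1]. The domain of a Lipschitz section is a countable union of measurable sets, on each of which the section consists of $Q$ single valued Lipschitz sections. Its graph is a current with no boundary over the interior of the domain.
- **Regularity** [St, Theorems 1.5 and 1.7 in the arXiv version]. Let $\Sigma$ be a compact, oriented minimal submanifold of dimension $m\ge3$ in a closed Riemannian manifold. Let $N$ be a $Q$-valued $L^2_1$ section of its normal bundle that minimizes the second variation of area, summed over the sheets, for its boundary values. Then $N$ is locally Hölder continuous. Off a closed set of Hausdorff dimension at most $m-2$, it consists locally of $Q$ classical Jacobi fields, any two of which are identical or nowhere equal.

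The first two results define the derivatives $\nabla N_l$ almost everywhere. Set
$$\mathcal J(N)=\int_M\sum_l\big(|\nabla N_l|^2+\operatorname{Ric}(N_l,N_l)\big).$$
The next two lemmas can be checked on the oriented double cover, so their proofs assume that $M$ is oriented.

**Lemma 2.2** (after [LPZ]): *If $N$ is a $Q$-valued $L^2_1$ section of $\mathbb E$, then $\mathcal J(N)=\int_M\sum_l(|dN_l|^2+|d^*N_l|^2)$.*

***Proof of Lemma 2.2***: Let $y$ be the tautological section over the total space of $\mathbb E$. Define an $(m-1)$-form on this total space by
$$\Theta=\sum_{i,j}\langle y_j,(\nabla y)_i\rangle\wedge\iota_{e_j}\iota_{e_i}\mathrm{vol}.$$
A smooth section $u$ pulls $\Theta$ back to $\iota_{J(u,u)}\mathrm{vol}$. By (2.1),
$$u^*d\Theta=(|\nabla u|^2+\operatorname{Ric}(u,u)-|du|^2-|d^*u|^2)\,\mathrm{vol}.$$
This is a pointwise identity in the 1-jet of $u$, so it holds almost everywhere for each $N_l$.

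It therefore suffices to prove that $\int\sum_lN_l^*d(\chi\Theta)=0$ for each member $\chi$ of a partition of unity subordinate to small balls. If $N$ is Lipschitz, this holds because its graph has no boundary. The integrand is $O(\sum_l|N_l|^2+|\nabla N_l|^2)$, so the general case follows from the approximation result. ∎

**Lemma 2.3**: *Suppose that $\mathcal J(N)\le0$. Then $\mathcal J(N)=0$ and $N$ is Hölder continuous. Off a closed set $Z'$ of Hausdorff dimension at most $m-2$, it consists locally of smooth, closed and coclosed forms, any two of which are identical or nowhere equal.*

***Proof of Lemma 2.3***: By Lemma 2.2, $N$ is an absolute minimizer of $\mathcal J$, and $dN_l=0$ and $d^*N_l=0$ almost everywhere. It remains to exhibit $\mathcal J$ as a second variation of area.

Split $T\mathbb E$ using the Levi-Civita connection. Near the zero section, give the vertical part the fiber metric. Give the horizontal part $1+\frac1m\operatorname{Ric}(y,y)$ times the metric of $M$. Extend this metric to the sphere bundle that compactifies the fibers.

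The zero section is fixed by the local isometry $y\mapsto-y$, so it is totally geodesic. Its normal connection is $\nabla$. The graph of $tu$ has volume density
$$1+\tfrac12t^2\big(|\nabla u|^2+\operatorname{Ric}(u,u)\big)+O(t^4).$$
So the second variation is $\mathcal J$, and the regularity result applies. ∎

### c) Proof of Theorem 1.2

The argument is divided into four steps.

*Step 1*: By (2.2), the sequence $\|\nabla\hat a_n\|_2$ is bounded and $\|\hat a_n\wedge\hat a_n\|_2\to0$. Work in a local orthonormal frame. If $\Phi$ is a $G$-invariant Lipschitz function on $\mathbb R^m\otimes\mathfrak g$, then
$$|d\,\Phi(\hat a_n)|\le c_0\operatorname{Lip}(\Phi)\,(|\nabla\hat a_n|+|\hat a_n|). \tag{2.4}$$

Apply (2.4) and Rellich's theorem to the distance functions from a countable dense set of orbits. This gives a subsequence for which $[\hat a_n]$ converges almost everywhere and $|\hat a_n|$ converges in $L^2$. The limit has commuting components, so it is a section $\nu$ of $\mathbb E/W$. The convergence holds in $L^2$, and $\|\nu\|_2=1$. Moreover, $\int\operatorname{Ric}(\hat a_n,\hat a_n)\to\int\operatorname{Ric}(\nu,\nu)$.

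*Step 2*: Let $Q=|W|$ and let $N$ be the $Q$-valued section $\{w\nu\}_{w\in W}$. Fix a constant tuple $S$. By Lemma 2.1 and McShane's extension theorem, the function $\xi\mapsto\mathcal G(\{w\xi\},S)$ extends to a $G$-invariant function on $\mathbb R^m\otimes\mathfrak g$ with Lipschitz constant at most $c_0$.

Pass to the weak limit in (2.4). This shows that $N$ is of class $L^2_1$, with $\varphi$ a multiple of a weak $L^2$ limit of $|\nabla\hat a_n|+|\hat a_n|$. Write $|\nabla\nu|^2=Q^{-1}\sum_l|\nabla N_l|^2$.

*Step 3*: This step proves that
$$\int_M|\nabla\nu|^2\le\liminf_{n\to\infty}\int_M|\nabla\hat a_n|^2. \tag{2.5}$$
Define $u_n(v)=\varsigma(\hat a_n(v))$ on the unit tangent bundle of $M$. These functions are bounded in $L^2_1$ and converge in $L^2$ to $u(v)=\varsigma(\nu(v))$. Their horizontal derivatives obey $|\nabla^hu_n|\le|(\nabla\hat a_n)(v)|$.

Up to a null set, $M$ is a countable union of sets on which each $N_l$ is Lipschitz. Over such a set, and for a given $l$, the function $u$ agrees at each point with one of the finitely many functions $wN_l(v)$. Sobolev functions have the same derivative almost everywhere on the set where they agree. Hence $|\nabla^hu|=|(\nabla N_l)(v)|$ almost everywhere.

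The averages of $|(\nabla\hat a_n)(v)|^2$ and $|\nabla^hu|^2$ over a fiber are thus $\frac1m|\nabla\hat a_n|^2$ and $\frac1m|\nabla\nu|^2$. Weak lower semicontinuity of $\|\nabla^hu_n\|_2$ gives (2.5).

*Step 4*: Equations (2.2) and (2.5) imply that $\mathcal J(N)\le0$, so Lemma 2.3 applies. Since $\mathcal J(N)=0$, the same two equations give the limits asserted for $\|\nabla\hat a_n\|_2$ and $r_n^{-1}\|F_{A_n}\|_2$.

The set $M-Z'$ is connected and dense. So the number of distinct sheets of $N$ has a constant value $k$ on $M-Z'$, and by continuity it is at most $k$ everywhere. The set $Z$ is the set where this number is less than $k$. Hence $Z\subset Z'$.

Near a point of $M-Z$, the $k$ distinct sheets stay apart. Each is then a single valued $L^2_1$ form that is closed and coclosed, and is therefore smooth. ∎

## 3. Level sets

From now on $p$ is admissible and $\mathfrak F_p$ is bounded, so $\|\hat f\|_p\le c_0\varepsilon$. The definition of $q$ implies that $q\ge p$ and $q(\frac1p-\frac1m)<1$. Fix $\tau>q$ with $\tau(\frac1p-\frac1m)<1$.

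### a) An iteration lemma

**Lemma 3.1**: *Given $K\ge1$, there exists $\kappa>1$ with the following property. Let $\varepsilon\in(0,1]$. Let $V:[0,1]\to[0,\infty)$ be a nonincreasing function with $V(0)\le\kappa^{-1}$ and*
$$V(t)^{1-2/m}\le K(t-s)^{-4}\big(V(s)+\varepsilon^2V(s)^{1-2/p}\big)\qquad\text{for all } s<t. \tag{3.1}$$
*Then $V(1)\le\kappa\varepsilon^\tau$. If $p>m$, then $V(1)=0$.*

***Proof of Lemma 3.1***: Recall that if $v_{j+1}\le C^{j+1}v_j^{\gamma}$ with $\gamma>1$, and if $v_0$ is small in terms of $C$ and $\gamma$, then $v_j\to0$.

Suppose that $V(\frac12)>\varepsilon^p$. Then $\varepsilon^2V^{1-2/p}\le V$ on $[0,\frac12]$. The recalled fact applies to $v_j=V(\frac12-2^{-j-1})$ with $\gamma=\frac m{m-2}$. It gives $V(\frac12)=0$, a contradiction. So $V(\frac12)\le\varepsilon^p$.

Now suppose that $V(s)\le C\varepsilon^\beta$ with $\beta\ge p$. Then (3.1) gives $V(t)\le C'\varepsilon^{\beta'}$ for $t>s$, where $C'$ depends on $C$, $K$ and $t-s$, and
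$$\beta'=\beta+\tfrac{2m}{m-2}\big(1-\beta(\tfrac1p-\tfrac1m)\big).$$
The gain $\beta'-\beta$ has a positive lower bound for $\beta\in[p,\tau]$. So a fixed number of steps reaches the exponent $\tau$.

If $p>m$, use $V+\varepsilon^2V^{1-2/p}\le2V^{1-2/p}$. The recalled fact then applies with $\gamma=(1-\frac2p)/(1-\frac2m)>1$. ∎

### b) An upper bound for $|\hat a|$

**Lemma 3.2**: *There exists $\kappa>1$, depending only on $M$, $G$, $p$ and the bound for $\mathfrak F_p$, such that if $r\ge\max(1,\|\mathfrak a\|_2)$, then*
$$\int_{|\hat a|>\kappa}|\hat a|^q\le\kappa\,\varepsilon^q .$$

***Proof of Lemma 3.2***: Let $u=|\hat a|$. By (2.3),
$$\operatorname{div}J(\hat a,\hat a)\ge\tfrac12|du|^2-c_0(|\hat f|^2+u^2),\qquad J(\hat a,\hat a)=u\,du+O(u|\hat f|).$$
Multiply the inequality by $(1-k/u)_+$ and integrate by parts. The derivative of this factor contributes $\frac ku(|du|^2+O(|du||\hat f|))$ where $u>k$. Therefore
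$$\int_{u>k}|du|^2\le c_0\int_{u>k}(|\hat f|^2+u^2).$$

Set $v=(u-k)_+$ and $X=\{u>k\}$. Then $|X|\le k^{-2}$ and $\|v\|_2^2\le|X|^{2/m}\|v\|_{2m/(m-2)}^2$. For $k\ge c_0$, the inequalities of Sobolev and Hölder thus give
$$\|v\|^2_{2m/(m-2)}\le c_0\big(k^2|X|+\varepsilon^2|X|^{1-2/p}\big).$$

Consequently $V(t)=|\{u>(1+t)k\}|$ obeys (3.1), with $K=c_0$ and with $\varepsilon/k$ in place of $\varepsilon$. Lemma 3.1 gives $|\{u>2k\}|\le c_0(\varepsilon/k)^\tau$ for all $k\ge c_0$. Since $\tau>q$, summing over dyadic values of $k$ proves the lemma. ∎

Set $\Gamma=1+|\hat a|+|\hat f|$. By Lemma 3.2, $\Gamma$ is at most a constant plus a function with $L^p$ norm at most $c_0\varepsilon$. So every measurable set $X$ obeys
$$\int_X\Gamma^2\le c_0\big(|X|+\varepsilon^2|X|^{1-2/p}\big). \tag{3.2}$$

## 4. The distance to an orbit

Sections 4 and 5a assume the hypotheses of Theorem 1.3 and take $r=r_n$. Fix an orthonormal frame on a ball $B$ centered at $x$, and a representative $\xi\in\mathbb R^m\otimes\mathfrak t$ of $\nu(x)$. The constant $c_0$ may now depend on these choices. It does not depend on the parameters $\ell$, $\eta$ and $\rho$ introduced below.

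### a) The reduction to $L$

Write $\mathfrak g=\mathfrak l\oplus\mathfrak l^\perp$, and let $\mathfrak z$ be the center of $\mathfrak l$. Each $\xi_j$ lies in $\mathfrak z$. Since $L$ is connected, it acts trivially on $\mathfrak z$.

The operators $\operatorname{ad}\xi_j$ are skew, they commute, and they have no common kernel in $\mathfrak l^\perp$. So for $w\in\mathbb R^m\otimes\mathfrak l^\perp$,
$$\tfrac12\sum_{i,j}\big|[\xi_i,w_j]-[\xi_j,w_i]\big|^2+\Big|\sum_j[\xi_j,w_j]\Big|^2=\sum_{i,j}\big|[\xi_i,w_j]\big|^2\ge c_0^{-1}|w|^2. \tag{4.1}$$

Let $\delta$ be the function on $B$ that gives the distance from $\hat a$ to the orbit $G\xi$. It obeys $\delta\le c_0\Gamma$ and $|d\delta|\le|\nabla\hat a|+c_0\Gamma$. Choose $\delta_0\le1$ smaller than the radius of a tubular neighborhood of the orbit, and let $\Omega=\{\delta<\delta_0\}$.

Over $\Omega$, consider the points of $P$ at which $\xi$ is the point of the orbit nearest to $\hat a$. They form a smooth reduction of $P$ to $L$. With respect to this reduction, write
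$$A=A^L+\alpha,\qquad\hat a=\hat a^{\mathfrak l}+b,$$
where $\alpha$ and $b$ take values in $\mathfrak l^\perp$. Let $\nabla'$ be the covariant derivative defined by $A^L$ and the Levi-Civita connection. View $\xi$ as the $\mathfrak z$ valued 1-form with constant components in the frame. Then $\nabla'\xi=O(1)$ and $|b|\le|\hat a-\xi|=\delta$.

The difference $\hat a-\xi$ is normal to the orbit, which means that $\sum_j[\xi_j,b_j]=0$. This identity and its derivative give
$$\sum_j\langle b_j,[\alpha_i,\xi_j]\rangle=0,\qquad\sum_{i,j}\langle\nabla_i'b_j,[\alpha_i,\xi_j]\rangle=O(|\alpha||b|). \tag{4.2}$$

Let $\beta_{ij}=[\xi_i,b_j]-[\xi_j,b_i]$. By (4.1), $|\beta|$ is comparable to $|b|$. Since $[\mathfrak l,\mathfrak l^\perp]\subset\mathfrak l^\perp$,
$$\begin{aligned}(\nabla_i\hat a_j)^\perp&=\nabla'_ib_j+[\alpha_i,\xi_j]+O(\delta|\alpha|),\\ [\hat a_i,\hat a_j]^\perp&=\beta_{ij}+O(\delta|b|),\qquad[\hat a_i,\hat a_j]^{\mathfrak l}=O(\delta^2).\end{aligned} \tag{4.3}$$

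Let $S=\sum_{i,j}|[\alpha_i,\xi_j]|^2$, which is comparable to $|\alpha|^2$. Take the skew part and the trace of the first line of (4.3), and apply (4.1) to $\alpha$. If $\delta_0$ is small, this gives
$$S\le c_0(|\nabla'b|^2+|\hat f|^2). \tag{4.4}$$
Squaring the same line and using (4.2) gives
$$|\nabla\hat a|^2\ge(1-c_0\delta)(|\nabla'b|^2+S)-c_0. \tag{4.5}$$
In particular, for small $\delta_0$,
$$|\alpha|\le c_0(|\nabla\hat a|+1)\qquad\text{and}\qquad r|b|\le c_0|D\hat a|. \tag{4.6}$$

Define $h\ge0$ on $\Omega$ by $h^2=|\nabla'b|^2+|\alpha|^2+r^2|b|^2$.

**Lemma 4.1**: *If $\delta_0$ is small and $r$ is large, then the following hold on $\Omega$.*

- *The vector field $J_1=J(\hat a-\xi,\hat a)$ obeys*
$$\operatorname{div}J_1\ge c_0^{-1}|D\hat a|^2-c_0\Gamma^2,\qquad J_1=\delta\,d\delta+O(\delta\Gamma).$$
- *The vector field $J_2=J(b,\hat a)$ obeys*
$$\operatorname{div}J_2\ge c_0^{-1}h^2-c_0\big(|\hat f|^2+|b|^2|\nabla\hat a|^2\big),\qquad J_2=|b|\,d|b|+O\big(|b|(\delta h+|\hat f|)\big).$$

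***Proof of Lemma 4.1***: The two bullets are treated in turn.

*Step 1*: Since $\nabla_i\xi_j=[\alpha_i,\xi_j]+O(1)$, equations (4.2) and (4.3) give
$$\langle\nabla\xi,\nabla\hat a\rangle\le(1+c_0\delta)S+c_0(1+|\nabla\hat a|).$$
By (4.4) and (4.5), $(1+c_0^{-1})S\le|\nabla\hat a|^2+c_0\Gamma^2$ when $\delta_0$ is small. After decreasing $\delta_0$ again, it follows that
$$\langle\nabla\xi,\nabla\hat a\rangle\le(1-c_0^{-1})|\nabla\hat a|^2+c_0\Gamma^2 .$$
Next, $[\hat a_i,\xi_j]=[b_i,\xi_j]$. Antisymmetry in $i,j$ and (4.3) give
$$\sum_{i,j}\langle[\hat a_i,\xi_j],[\hat a_i,\hat a_j]\rangle=\tfrac12\sum_{i,j}\langle\beta_{ij},[\hat a_i,\hat a_j]^\perp\rangle\le\tfrac34\sum_{i,j}|[\hat a_i,\hat a_j]|^2.$$
Thus $\langle D(\hat a-\xi),D\hat a\rangle\ge c_0^{-1}|D\hat a|^2-c_0\Gamma^2$. By (4.6), $|D(\hat a-\xi)|\le c_0(|D\hat a|+1)$. The bound for $\operatorname{div}J_1$ now follows from (2.3).

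The first identity in (4.2) implies that $\langle\hat a-\xi,\nabla_i\xi\rangle=O(\delta)$. With (2.3), this gives the formula for $J_1$.

*Step 2*: Since $\nabla b=\nabla'b+[\alpha,b]$, equations (4.2) and (4.3) give
$$\langle\nabla b,\nabla\hat a\rangle=|\nabla'b|^2+O\big(\delta|\alpha||\nabla'b|+|\alpha||b|(1+|\nabla\hat a|)\big).$$
The $\mathfrak l^\perp$ part of $[\hat a_i,b_j]$ is $[\xi_i,b_j]+O(\delta|b|)$, and its $\mathfrak l$ part is $O(|b|^2)$. Hence
$$\sum_{i,j}\langle[\hat a_i,b_j],[\hat a_i,\hat a_j]\rangle=\tfrac12\sum_{i,j}|\beta_{ij}|^2+O(\delta|b|^2)\ge c_0^{-1}|b|^2.$$
Also $\operatorname{Ric}(b,\hat a)=\operatorname{Ric}(b,b)$ and $|Db|\le c_0h$. Insert these facts in (2.3) and use (4.4) to control $|\alpha|$. When $r$ is large, the terms that are $O(|b|^2)$ are absorbed by $r^2|b|^2$. This proves the bound for $\operatorname{div}J_2$.

The formula for $J_2$ follows from (2.3), the first identity in (4.2), and (4.3). ∎

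The number $\delta_0$ is fixed from here on.

### b) An inequality on the whole ball

The next lemma makes no assumption that $\hat a$ is close to the orbit.

**Lemma 4.2**: *If $\phi$ is a Lipschitz function with compact support in $B$, then*
$$\int\phi^2|D\hat a|^2\le c_0\int\big(\delta^2|d\phi|^2+\phi^2\Gamma^2\big).$$

***Proof of Lemma 4.2***: Let $\zeta$ be a smooth function that equals 1 on $[0,\frac12\delta_0]$ and 0 on $[\frac34\delta_0,\infty)$. Since $L$ acts trivially on $\mathfrak z$, the $\mathfrak z$ component $\hat a^{\mathfrak z}$ is an ordinary $\mathfrak z$ valued 1-form on $\Omega$. Its derivative is
$$\nabla\hat a^{\mathfrak z}=(\nabla\hat a-[\alpha,b])^{\mathfrak z}. \tag{4.7}$$
So $\lambda=\zeta(\delta)\hat a^{\mathfrak z}$ extends by zero to a smooth $\mathfrak z$ valued 1-form on $B$. By (4.6), $|\lambda|+|\nabla\lambda|\le c_0(|\nabla\hat a|+1)$.

Define
$$J_3=J(\hat a,\hat a)-J(\xi,\lambda),$$
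where the second term uses the trivial connection on $B\times\mathfrak z$. Since $\nabla\xi=O(1)$ for this connection, (2.1) gives $\operatorname{div}J(\xi,\lambda)=O(|\nabla\hat a|+1)$. With (2.3), this yields
$$\operatorname{div}J_3\ge\tfrac12|D\hat a|^2-c_0\Gamma^2. \tag{4.8}$$

Where $\delta<\frac12\delta_0$, equation (4.7) shows that $J_3=J(\hat a-\xi,\hat a)+O(|\alpha||b|)$. Where $\delta\ge\frac12\delta_0$, one has $1+|\hat a|\le c_0\delta$. In both cases,
$$|J_3|\le c_0\,\delta\,(|\nabla\hat a|+1).$$
Multiply (4.8) by $\phi^2$, integrate by parts, and apply the Cauchy–Schwarz inequality. ∎

### c) The exceptional set

**Lemma 4.3**: *There exists $\ell_0\in(0,\frac14\delta_0)$ such that, if $0<\ell\le\ell_0$ and $\chi$ is a Lipschitz function with compact support in $B$, then*
$$\int_{\delta>\ell}\chi^2|d\delta|^2\le c_0\int_{\delta>\ell}(\chi^2+|d\chi|^2)\,\Gamma^2 .$$

***Proof of Lemma 4.3***: Let $R$ be the integral on the right, and set
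$$I=\int_{\ell<\delta<\delta_0/2}\chi^2|d\delta|^2,\qquad I'=\int_{\delta\ge\delta_0/2}\chi^2|D\hat a|^2 .$$
It suffices to bound $I+I'$ by $c_0R$.

*Step 1*: Let $\psi=(1-\ell/\delta)_+$, and let $\zeta=\zeta(\delta)\in[0,1]$ be the cutoff from the previous proof. Multiply the inequality for $\operatorname{div}J_1$ by $\chi^2\psi\zeta$ and integrate:
$$c_0^{-1}\int\chi^2\psi\zeta|D\hat a|^2\le c_0R-\int d(\chi^2\psi\zeta)\cdot J_1 .$$
The last term has three parts, which are estimated with the formula $J_1=\delta\,d\delta+O(\delta\Gamma)$.

- Where $\delta>\ell$, one has $d\psi=(1-\psi)\delta^{-1}d\delta$. So this part is at most $-\frac12\int_{\delta>\ell}\chi^2\zeta(1-\psi)|d\delta|^2+c_0R$.
- The part with $d\zeta$ is at most $c_0(I'+R)$.
- The part with $d\chi$ is at most half of the left side plus $c_0R$.

The weights $\psi$ and $1-\psi$ sum to 1, and $|d\delta|^2\le2|D\hat a|^2+c_0\Gamma^2$. Therefore
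$$I\le c_0(I'+R). \tag{4.9}$$

*Step 2*: Let $\omega$ equal 0 where $\delta\le\ell$, equal 1 where $\delta\ge\frac12\delta_0$, and equal $\ln(\delta/\ell)/\ln(\delta_0/2\ell)$ in between. Lemma 4.2 with $\phi=\chi\omega$ gives
$$I'\le\frac{c_0}{(\ln(\delta_0/2\ell))^2}\,I+c_0R. \tag{4.10}$$
The constants in (4.9) and (4.10) do not depend on $\ell$. So if $\ell$ is small, these two inequalities imply that $I+I'\le c_0R$. ∎

Let $B_\rho$ be the ball of radius $\rho$ centered at $x$. The symbol $c_*$ is used like $c_0$, except that it may depend on $\eta$ and $\rho$.

**Proposition 4.4**: *Given $\eta\in(0,\frac12\ell_0]$, there exists $\rho>0$ such that for all large $n$, the set $H=\{\delta\ge3\eta\}\cap B_{2\rho}$ obeys*
$$|H|\le c_*\varepsilon^q\qquad\text{and}\qquad\int_H(|D\hat a|^2+\Gamma^2)\le c_*\varepsilon^{2p-2}.$$
*If $p>m$, then $H$ is empty for large $n$.*

***Proof of Proposition 4.4***: Since $\nu$ is continuous, there exists $\rho$ such that $B_{4\rho}\subset B$ and $\nu$ has distance less than $\eta$ from $G\xi$ on $B_{4\rho}$. For $t\in[0,1]$, set
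$$V(t)=\big|\{\delta>(1+t)\eta\}\cap B_{(4-t)\rho}\big| .$$
Theorem 1.2 implies that $V(0)\to0$ as $n\to\infty$.

Given $s<t$, let $\ell=(1+s)\eta$. Choose $\chi$ equal to 1 on $B_{(4-t)\rho}$, with support in $B_{(4-s)\rho}$ and with $|d\chi|\le c_*(t-s)^{-1}$. Apply Sobolev's inequality to $\chi\min(\eta,(\delta-\ell)_+)$, and then use Lemma 4.3 and (3.2). The result is (3.1) with $K=c_*$.

Lemma 3.1 now gives $V(1)\le c_*\varepsilon^q$ for large $n$. If $p>m$, it gives $V(1)=0$, so the open set $\{\delta>2\eta\}\cap B_{3\rho}$ is empty.

For the energy bound, take $\chi$ equal to 1 on $B_{2\rho}$ with support in $B_{3\rho}$. Apply Lemma 4.2 to $\phi=\chi\min(1,(\delta-2\eta)_+/\eta)$. Then use Lemma 4.3 with $\ell=2\eta$, and (3.2). This gives
$$\int_H(|D\hat a|^2+\Gamma^2)\le c_*\big(V(1)+\varepsilon^2V(1)^{1-2/p}\big).$$
The right side is at most $c_*\varepsilon^{2p-2}$, both when $p=2$ and when $q=2p$. ∎

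## 5. Curvature bounds and convergence

### a) The part orthogonal to $\mathfrak l$

**Proposition 5.1**: *Fix a sufficiently small $\eta$, and take $\rho$ and $H$ from Proposition 4.4. If $s\in\{2,p\}$ and $n$ is large, then*
$$\int_{B_\rho-H}|b|^{s-2}h^2\le c_*\varepsilon^{2s-2}.$$

***Proof of Proposition 5.1***: Let $\chi$ take values in $[0,1]$, equal 1 on $B_\rho$, and have support in $B_{2\rho}$. Let $\theta$ equal 1 where $\delta\le3\eta$, equal 0 where $\delta\ge4\eta$, and be linear in $\delta$ in between. Set $\phi=\chi^s\theta$, and define
$$\Lambda=\int\phi^2|b|^{s-2}h^2,\qquad\Phi=\int\phi^2|b|^{s-2}|\hat f|^2,\qquad\Psi=\int|d\phi|^2|b|^s .$$
Note that $r^2\int\phi^2|b|^s\le\Lambda$. Three steps bound $\Lambda$.

*Step 1*: The vector field $\phi^2|b|^{s-2}J_2$ is Lipschitz and has compact support in $\Omega$, so its divergence has integral zero. The formula for $J_2$ in Lemma 4.1 gives the following bounds on the support of $\phi$:
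$$-d(|b|^{s-2})\cdot J_2\le c_0|b|^{s-2}h\,(\eta h+|\hat f|),\qquad|J_2|\le c_0|b|(h+|\hat f|).$$
Combine these with the lower bound for $\operatorname{div}J_2$. If $\eta$ is small, the result is
$$\Lambda\le c_0\Big(\Phi+\Psi+\int\phi^2|b|^s|\nabla\hat a|^2\Big).$$

*Step 2*: Apply Lemma 4.2 to the function $\phi|b|^{s/2}$. On its support, $\delta\le4\eta$, $|d|b||\le h$ and $\Gamma\le c_0+|\hat f|$. Hence
$$\int\phi^2|b|^s|\nabla\hat a|^2\le c_0\big((\eta^2+\varepsilon^2)\Lambda+\Phi+\Psi\big).$$
For small $\eta$ and large $n$, Steps 1 and 2 thus give
$$\Lambda\le c_0(\Phi+\Psi). \tag{5.1}$$

*Step 3*: Fix a small $\mu>0$. Young's inequality gives
$$|b|^{s-2}|\hat f|^2\le\mu r^2|b|^s+c_\mu\varepsilon^{s-2}|\hat f|^s,\qquad|d(\chi^s)|^2\le\mu r^2\chi^{2s}+c_\mu\varepsilon^{2s-2},$$
where $c_\mu$ depends on $\mu$, $s$ and $\rho$. Since $\|\hat f\|_s\le c_0\varepsilon$, the first inequality implies that $\Phi\le\mu\Lambda+c_0c_\mu\varepsilon^{2s-2}$.

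The second inequality bounds the part of $\Psi$ that comes from $d(\chi^s)$ in the same way. The part that comes from $d\theta$ is supported in $H$. By Proposition 4.4, it is at most $c_*\varepsilon^{2p-2}\le c_*\varepsilon^{2s-2}$.

Choose $\mu$ so that the terms $\mu\Lambda$ are absorbed in (5.1). Then $\Lambda\le c_*\varepsilon^{2s-2}$. ∎

### b) Proof of Theorem 1.3

Take $U=B_\rho$ and $H_n=H\cap U$. The volume bound is part of Proposition 4.4. Recall that $|F_A|\le r^2|\hat a\wedge\hat a|+|\mathfrak f|$.

If $p=2$, then Proposition 4.4 gives
$$\int_Hr^4|\hat a\wedge\hat a|^2\le r^2\int_H|D\hat a|^2\le c_* .$$
If $p>2$, then $q=2p$, and Lemma 3.2 with Proposition 4.4 gives
$$\int_Hr^{2p}|\hat a\wedge\hat a|^p\le c_0r^{2p}\int_H|\hat a|^{2p}\le c_0r^{2p}\big(|H|+\varepsilon^{2p}\big)\le c_* .$$
This proves the first bullet.

Over $U-H_n$, Proposition 5.1 with $s=2$ gives $\|\alpha\|_2\le c_*\varepsilon$. With $s=p$ it gives $\|b\|_p\le c_*\varepsilon^2$. Since $\mathfrak a^\perp=rb$, and since
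$$|F_A-\mathfrak a^{\mathfrak l}\wedge\mathfrak a^{\mathfrak l}|\le|\mathfrak f|+c_0r^2|b|$$
on this set, the second bullet follows.

If $\nu$ is regular and $x\notin Z$, then $\mathfrak l=\mathfrak t$, so $\mathfrak a^{\mathfrak l}\wedge\mathfrak a^{\mathfrak l}=0$. The two bullets then bound $\|F_{A_n}\|_{L^p(U)}$. Finitely many such balls cover any compact subset of $M-Z$. ∎

### c) Proof of Theorem 1.1

Here $q=2p$, and $L^p_1$ embeds compactly in $L^{2p}$. The proof uses Uhlenbeck's theorem [U] in the following form. On a compact manifold, possibly with boundary, a sequence of $G$ connections with curvature bounded in $L^p$, $p>m/2$, has a subsequence that converges weakly in $L^p_1$ after applying $L^p_2$ automorphisms.

*Step 1*: Suppose that $\{r_n\}$ is bounded. Lemma 3.2, with a fixed value of $r$, bounds $\mathfrak a_n$ in $L^{2p}$. So $F_{A_n}$ is bounded in $L^p$, and Uhlenbeck's theorem applies.

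In the resulting gauge, $A_n$ is bounded in $L^{2p}$ in local trivializations. Hence $(d+d^*)\mathfrak a_n$ is locally bounded in $L^p$. The elliptic estimate for $d+d^*$ bounds $\mathfrak a_n$ in $L^p_1$. This proves the first bullet.

*Step 2*: Suppose that $r_n\to\infty$, and take the subsequence and the form $\nu$ from Theorem 1.2. Convergence almost everywhere and Lemma 3.2 imply convergence in $L^{2p}$.

Now let $p>m$, and fix $x$ and a small $\eta$. Proposition 4.4 and its proof give a ball about $x$ on which $[\hat a_n]$ has distance at most $4\eta$ from $\nu$ for all large $n$. Since $M$ is compact, the convergence is uniform. This proves Item 1).

*Step 3*: Suppose that $\nu$ is regular. Exhaust $M-Z$ by compact submanifolds with boundary. Theorem 1.3, Uhlenbeck's theorem and a diagonal argument give one subsequence such that, on each of these submanifolds, $g_n^*A_n$ converges weakly in $L^p_1$ for suitable $g_n$. Call the limit $A$.

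As in Step 1, $g_n^*\hat a_n$ is bounded in $L^p_1$ in the interior. So a further diagonal subsequence converges locally in $L^{2p}$ to some $\hat a$. The products of the connection forms with $g_n^*\hat a_n$ then converge locally in $L^p$, and $\hat f_n\to0$ in $L^p$. By the elliptic estimate, $g_n^*\hat a_n$ converges to $\hat a$ strongly in $L^p_{1;loc}$. The limit obeys $d_A\hat a=0$, $d_A^*\hat a=0$ and $[\hat a]=\nu$.

*Step 4*: Let $\tilde\nu$ be a local lift of $\nu$. Its stabilizer in $G$ is $T$ at every point. So there is a unique section $\sigma$ of $P/T$, viewed as an embedding of $\mathfrak t$ in $\mathfrak g_P$, with $\hat a=\sigma\tilde\nu$. This section is a smooth function of the base point and of $\hat a$, so it is of class $L^p_1$.

Its covariant derivative is given by a 1-form $\alpha$ with values orthogonal to $\sigma\mathfrak t$, and
$$\nabla_i\hat a_j=\sigma\nabla_i\tilde\nu_j+[\alpha_i,\hat a_j].$$
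Both $\hat a$ and $\tilde\nu$ are closed and coclosed. So the tensor $[\alpha_i,\hat a_j]$ is symmetric and trace free, and (4.1) forces $\alpha=0$.

Replacing $\tilde\nu$ by $w\tilde\nu$ replaces $\sigma$ by $\sigma w^{-1}$. The local embeddings therefore define a covariantly constant map $\sigma:\mathcal T\to\mathfrak g_P$ with $\hat a=\sigma\nu$. This proves Item 2). ∎
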